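\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{subsection}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\newcommand{\D}{\mathrm{D}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Hitch}{\mathrm{Hitch}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
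\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}

\title{Geometric Langlands correspondence for $GL_n$ with arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For a curve with a level divisor, we construct an equivalence between cuspidal Whittaker $D$-modules on the stack of rank $n$ bundles with level structure and ind-coherent sheaves on irreducible local systems whose slopes are bounded by the level. The singularities are arbitrary, and their formal types are allowed to vary. We also show that the Whittaker-normalized Hecke eigensheaf of any local system of rank $n$ is unique. The two sides are linked by localizing Weyl modules at the critical level.
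\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{}
Let $X$ be a connected smooth projective curve over $\bC$, of genus $g$, with canonical bundle $\omega$. Let $\m=\sum_{x\in S}m_xx$ be a nonzero effective divisor with support $S$, and put
\[
U=X-S,\qquad L=\omega(\m).
\]
We assume $\deg L\geq0$, which excludes only $X=\mathbb P^1$ with $\deg\m=1$. A \emph{local system} is an algebraic vector bundle with connection on $U$. We call it \emph{bounded} if its slopes at each $x\in S$ are at most $m_x-1$. Any local system is bounded once $\m$ is large enough.

\subsection{}
Beilinson and Drinfeld \cite{BD} used modules over the affine Lie algebra at the critical level to attach Hecke eigensheaves to opers. Frenkel and Gaitsgory \cite{FG1,Fr} proposed to extend this to ramified local systems. The twisted global section functors of Chen and Fortuna \cite{CF}, which are built from Weyl modules, and the localization theorem of Raskin and Yang \cite{RY} belong to the local part of that program, at points where the local system is regular. Its global aim is a correspondence for local systems with arbitrary singularities.

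The unramified correspondence is now a theorem \cite{GLC}. With ramification, the case of rank one is the Fourier transform of Laumon \cite{La2}. In higher rank, eigensheaves have been constructed for special families \cite{He,HNY,KY}, for opers with singularities \cite{Fr,Zh} (non-vanishing at deep level is a conjecture in \cite{Zh}), for irreducible connections with regular singularities \cite{Fa}, and for certain tame $\ell$-adic local systems \cite{OA}. Here we prove an equivalence of categories for $GL_n$, with no restriction on the singularities.

\subsection{}
We first describe the automorphic side. Put $\cP=\cP_n=L^{n-1}\oplus\dots\oplus L\oplus\cO$. Let $Y=Y_n$ be the stack of rank $n$ bundles $\cM$ on $X$ with an isomorphism $\cM|_\m\simeq\cP|_\m$. Let $Y^d$ be the component where $\deg\cM=\deg\cP+d$. The group $G_\m=\mathrm{Aut}(\cP|_\m)$ acts on $Y$. Let $N_\m\subset G_\m$ be the upper triangular unipotent subgroup. The entries just above the diagonal are sections of $\omega(\m)|_\m$, and the sum of their residues is a character $\psi$ of $N_\m$. Define
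\[
\Wh(Y)=\D(Y)^{N_\m,\psi}\subset\D(Y).
\]
This is the global form of Raskin's adolescent Whittaker category \cite{Ra}. Let $\Wh(Y)_\cusp$ be the subcategory of objects whose constant terms vanish (see \S\ref{ct}).

Let $H:\D(Y)\to\D(Y\times U)$ be the Hecke functor that integrates over all $\cM'\supset\cM$ with $\cM'/\cM$ of length one at $z\in U$. We put no shift in its definition. The iterate $H^d$ is equivariant for the symmetric group $\Sigma_d$. As in \cite{FGV2}, a \emph{Hecke eigensheaf} with eigenvalue $E$ is an object $\cF$ with an isomorphism $H\cF\simeq\cF\boxtimes E$ which is \emph{symmetric}, that is, whose second iterate is $\Sigma_2$-equivariant. All iterates are then equivariant.

\subsection{}
On the spectral side, let $\LS$ be the prestack of families of bounded local systems of rank $n$. Its $T$-points, for $T$ an affine derived scheme almost of finite type, are the rank $n$ bundles on $T\times U$ with a connection along $U$ whose geometric fibers are bounded. Let $\cE$ be the universal local system. The irreducible locus need not be open, since the formal exponents vary, so we use a support condition. Let
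\[
\IndCoh(\LS)_\irr\subset\IndCoh(\LS)=\lim_{T\to\LS}\IndCoh(T)
\]
consist of the objects whose $!$-pullback vanishes on every family all of whose geometric fibers are reducible.

\subsection{Statement of the Main Theorem}
\begin{thm}\label{main}
There is an equivalence of categories
\[
\bL:\Wh(Y)_\cusp\xrightarrow{\ \sim\ }\IndCoh(\LS)_\irr
\]
together with a symmetric isomorphism $(\bL\otimes\mathrm{id})\circ H\simeq\cE\otimes\bL$.
\end{thm}

This is a categorical de Rham counterpart of Lafforgue's correspondence between cuspidal representations and irreducible Galois representations. Its proof uses the following result, which also covers reducible local systems.

\begin{thm}\label{eigen}
Let $E$ be a local system of rank $n$.
\begin{enumerate}
\item $E$ is the eigenvalue of a nonzero Hecke eigensheaf on $Y$ if and only if it is bounded.
\item If $E$ is bounded, there is a nonzero eigensheaf $\cF_E\in\Wh(Y)$ such that every eigensheaf in $\Wh(Y)$ with eigenvalue $E$ is isomorphic to the tensor product of $\cF_E$ with a complex of vector spaces. On each $Y^d$ it is a holonomic $D$-module placed in one degree.
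\item If moreover $E$ is irreducible, then $\cF_E$ is cuspidal, and irreducible on each $Y^d$.
\end{enumerate}
\end{thm}

To our knowledge, neither the equivalence nor the uniqueness was known in this generality for any $n>1$. We do not treat other groups, and we do not assert an equivalence over the reducible locus.

\subsection{}
The proof has three parts.
\begin{itemize}
\item Localization of Weyl modules produces eigensheaves, and enough of them to generate. The construction is that of \cite{BD}. Its use for generation and vanishing follows Gaitsgory \cite{Ga}, and detecting non-vanishing by a Whittaker coefficient follows F\ae rgeman \cite{Fa}.
\item The Fourier transforms of Drinfeld and Laumon \cite{La1,FGV2} embed $\Wh(Y^d)_\cusp$ into $\D(U^d)^{\Sigma_d}$ and send $\cF_E$ to $E^{\boxtimes d}$. Unramified analogues are in \cite{FGV2,Be,Ly}. At Whittaker level the zero section never occurs, so these transforms are equivalences.
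\item The subcategory generated by the objects $E^{\boxtimes d}$ with $E$ irreducible is identified with sheaves on $\LS$. Since $U$ is not proper and $\LS$ is not algebraic, the adjunctions of the unramified theory are missing. We recover them by compactifying a family of local systems with holonomic $D$-modules of smaller rank.
\end{itemize}

\subsection{}
Section \ref{s1} deals with localization and Section \ref{s2} with Whittaker coefficients. Theorem \ref{eigen} is proved in Section \ref{s3}. In Section \ref{s4} we construct $\bL$ and reduce Theorem \ref{main} to two propositions, which are proved in Sections \ref{s5} and \ref{s6}.

\subsection{Conventions}\label{conv}
Categories are cocomplete DG categories, $\Hom$ is derived, and ``generated'' refers to colimits and shifts. Pullbacks and fibers of $D$-modules are taken with $!$ unless we say otherwise. The fibers of a local system are in degree $0$. A ``shift'' may depend on the connected component.

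A \emph{field} is the algebraic closure $k$ of a finitely generated extension of $\bC$, and a \emph{point} has values in a field. Our constructions make sense over any field and commute with extension of scalars. An object over $k$ is also viewed as an object over $\bC$ by restriction of scalars. We often use the following facts on schemes of finite type. A $D$-module or a quasi-coherent sheaf whose fibers at all points vanish is zero. The objects whose fibers vanish outside a set of points are generated by the skyscrapers at the points of that set. (See \cite{Ne}; for $D$-modules use the Cousin filtration.) The automorphism groups of points of $Y$ are unipotent. So the same facts hold on quasi-compact open substacks of $Y$, and de Rham cohomology is continuous there \cite{DG}.

Bounded local systems are closed under subquotients and extensions. A local system is bounded if and only if it extends to a bundle on $X$ on which the connection has poles bounded by $\m$. Equivalently, if a cyclic vector is killed by $\partial^n+v_1\partial^{n-1}+\dots+v_n$ near $x\in S$, then $v_i$ has a pole of order at most $im_x$ \cite{De}.

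Put $\cR_d=\D(U^d)^{\Sigma_d}$. For local systems $M$ and $E$,
\begin{equation}\label{sym}
\Hom_{\cR_d}(M^{\boxtimes d},E^{\boxtimes d})=\Sym^d\Hom(M,E).
\end{equation}
The complex $\Hom(M,E)$ lies in degrees $0$ and $1$. So \eqref{sym} is nonzero if $H^0\neq0$, and it vanishes if $H^0=0$ and $d>\dim H^1$. By the index formula \cite{De}, for fixed $M$ the number $\dim H^1$ is bounded as $E$ runs over bounded local systems of rank at most $n$. We fix a bound $e$ that works whenever $M$ is also bounded of rank at most $n$.

The equivariance of $H^d$ comes from Springer theory. On the fiber at $(z,\dots,z)$, the isotypic component of a partition is a shift of the Hecke functor for the corresponding representation of $GL_n$, and is zero if the partition has more than $n$ rows. Fix $z_0\in U$, and let $\tau$ be the sign component of the fiber of $H^n$ at $(z_0,\dots,z_0)$. Up to a shift, it is the pullback along $\cM\mapsto\cM(z_0)$. It is an equivalence $\D(Y^{d+n})\to\D(Y^d)$ commuting with $H$. For an eigensheaf we have $\tau\cF\simeq\cF\otimes\det E_{z_0}$. Finally, for a local system $M$ put
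\[
\Av^d_M(\cF)=\Hom_{\D(U^d)}(M^{\boxtimes d},H^d\cF)^{\Sigma_d}\in\D(Y).
\]
It sends an eigensheaf $\cF$ with eigenvalue $E$ to $\cF\otimes\Sym^d\Hom(M,E)$.

\section{Opers and localization at the critical level}\label{s1}

\subsection{}\label{center}
Let $\g=\mathfrak{gl}_n$ and fix $\omega^{1/2}$. An oper is a differential operator
\[
\theta=\partial^n+v_1\partial^{n-1}+\dots+v_n:\ \omega^{(1-n)/2}\to\omega^{(n+1)/2}.
\]
Its local system is locally $\cD/\cD\theta$. By the theorem of Feigin and Frenkel, the center of the completed enveloping algebra of $\hat\g_{crit}$ is the algebra of functions on opers on the punctured disc. We need three facts about it.
\begin{enumerate}
\item[(a)] The Laurent coefficients of $v_i$ have PBW degree $i$. Up to sign, their symbols are the Laurent coefficients of the $i$-th coefficient of the characteristic polynomial \cite[\S3]{BD}.
\item[(b)] On $\bV_m=\Ind_{t^m\g[[t]]}^{\hat\g_{crit}}\bC$ the center acts through the opers with $v_i\in t^{-im}\bC[[t]]$ \cite[\S3.8]{BD}.
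\item[(c)] On the Weyl module $\bV^\lambda=\Ind_{\g[[t]]}^{\hat\g_{crit}}V^\lambda$ it acts through the reduced scheme of $\lambda$-regular opers \cite{FG2}. The universal local system over this scheme extends to the disc.
\end{enumerate}
For $V^\lambda$ the standard representation or its dual, depending on conventions, the opers in (c) are those without monodromy and with exponents $0,1,\dots,n-2,n$. We then speak of a \emph{simple apparent singularity}.

\subsection{}
\begin{lemma}\label{good}
We have $\dim T^*Y=2\dim Y$.
\end{lemma}
\begin{proof}
A covector at $\cM$ is a section $\phi$ of $\mathcal{E}nd(\cM)\otimes L$. The Hitchin map goes to $\Hitch=\bigoplus_{i=1}^nH^0(L^i)$. As $H^1(L^i)=0$ for $i\geq1$, we have $\dim\Hitch=\dim Y-\binom n2\deg\m$. By homogeneity it is enough to show that the nilpotent cone has dimension at most $\dim Y+\binom n2\deg\m$.

We argue as in \cite{Gi}. A nilpotent $\phi$ strictly lowers a complete flag in $\cM$. After translating by $G_\m$, this flag is the standard one on $\m$. Then $\phi$ is killed by pullback to the stack of flagged bundles with compatible level structure. The set of covectors with this property is isotropic, and it is stable under the upper triangular subgroup of $G_\m$. That subgroup has codimension $\binom n2\deg\m$.
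\end{proof}

\subsection{}
Fix distinct points $y_1,\dots,y_l\in U$ and dominant weights $\lambda_1,\dots,\lambda_l$. The critical twisting on $Y$ is integral, so we identify twisted and ordinary $D$-modules. Let $\Delta\in\D(Y)$ be the localization of
\[
\mathbb M=\bigotimes_{x\in S}\bV_{m_x}\otimes\bigotimes_a\bV^{\lambda_a}.
\]
Up to a fixed line bundle, it is induced from the vector bundle $\bigotimes_aV^{\lambda_a}(\cM_{y_a})$. By Lemma \ref{good} it lies in one cohomological degree. The Lie algebra $\g_\m$ of $G_\m$ acts on $\mathbb M$ on the right, hence on $\Delta$.

Let $\Spec A$ be the scheme of opers on $U'=U-\{y_1,\dots,y_l\}$ that satisfy (b) at $S$ and (c) at the $y_a$. It is of finite type, and it carries a family $\cE_A$ of bounded local systems on $U$.

\begin{prop}\label{BD}
The centers act on $\Delta$ through $A$. After shifting $\Delta$, there is a symmetric $A\otimes U(\g_\m)$-linear isomorphism $H\Delta\simeq\Delta\otimes_A\cE_A$ on $Y\times U$.
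\end{prop}
\begin{proof}
Over $U'$ this is the Hecke property of Beilinson and Drinfeld \cite[\S\S2.8, 5.4--5.6]{BD}; see \cite{Fr,Zh,Fa} for level structures and insertions. We recall why insertions make no difference. Inserting the vacuum module $\bV_0$ at a moving point $z\in U'$ does not change $\Delta$. This gives an oper on $U'$ with coefficients in a commutative subalgebra of $\End\Delta$, whose expansions at the marked points are the actions of the centers. Hence $A$ acts. Localization turns convolution at $z$ into the Hecke functor, and the convolution of $\bV_0$ with a Satake sheaf is the tensor product of $\bV_0$, over its endomorphism algebra, with the corresponding bundle of the universal oper. The resulting isomorphism is functorial in the inserted modules.

A change of conventions can only dualize $\cE_A$ or twist it by a square root of $\cO_X$, and this affects nothing below. The isomorphism is symmetric up to a universal sign. That sign is $+$, because the sign component of $H^{n+1}$ vanishes on the diagonal.

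It remains to extend over the $y_a$. Both projections from the Hecke correspondence to $Y\times U$ are smooth and proper. So the cohomology sheaves of $H\Delta$ are coherent over $\cD_Y\boxtimes\cO_U$, as is $\Delta\otimes_A\cE_A$. By Kashiwara's lemma, such a module has no nonzero subquotient supported on $Y\times\{y_a\}$. Thus both sides lie in one degree and are the minimal extensions of their restrictions to $Y\times U'$. The isomorphism extends, with its linearity and symmetry.
\end{proof}

\subsection{}
\begin{prop}\label{gen}
Let $j:Y^\circ\to Y$ be a quasi-compact open substack. Then $j_*\D(Y^\circ)$ lies in the subcategory generated by the restrictions to the components $Y^d$ of eigensheaves with bounded eigenvalues, taken over all fields.
\end{prop}
\begin{proof}
It is enough to treat the direct image of a point $\cM_0\in Y^d$. This $D$-module is induced from the quasi-coherent direct image $\cO_{\cM_0}$. A map $\cM_0\to\cM$ between bundles of the same degree that respects the level structures is an isomorphism. So the point $\cM_0\to Y^d$ is the derived fiber, over the canonical section, of the map of total spaces
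\[
R\Gamma(X,\mathcal Hom(\cM_0,\cM))\to\Hom(\cM_0|_\m,\cM|_\m).
\]
By the Koszul resolution, $\cO_{\cM_0}$ lies in the subcategory generated by the tensor powers of the dual of $R\Gamma(X,\mathcal Hom(\cM_0,\cM))$. Up to a shift, these are the complexes
\[
R\Gamma\big(X^i,(\cM^*\otimes\cM_0\otimes\omega)^{\boxtimes i}\big).
\]
Since $\QCoh(X^i)$ is generated by skyscrapers, they lie in the subcategory generated by the bundles $\cM^*_{y_1}\otimes\dots\otimes\cM^*_{y_i}$, with $y_a$ points of $X$. A factor with $y_a\in S$ is trivialized by the level structure. Twisting by a fixed line bundle does not change $\cO_{\cM_0}$. So our $D$-module lies in the subcategory generated by the modules $\Delta|_{Y^d}$.

Finally, $\Delta$ lies in the subcategory generated by the objects $\Delta\otimes^L_Ak$, for $k$-points of $\Spec A$. These are eigensheaves by Proposition \ref{BD}.
\end{proof}

\begin{cor}\label{van}
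Let $M$ be a local system and $r\leq n$. Suppose that $H^0\Hom(M,E)=0$ for every bounded $E$ of rank $r$ over every field. Then $\Av^d_M=0$ on $\D(Y_r)$ for $d\gg0$.
\end{cor}
\begin{proof}
For $d$ large, $\Av^d_M$ kills all eigensheaves with bounded eigenvalue, by \S\ref{conv}. So it kills all objects $j_*j^*\cF$ as in Proposition \ref{gen}. The fiber of $\Av_M^d\cF$ at a given point depends only on the restriction of $\cF$ to some quasi-compact open substack.
\end{proof}

\subsection{}
\begin{prop}\label{exist}
For every bounded $E$ of rank $n$ there is an eigensheaf $\cF_E\in\Wh(Y)$ with eigenvalue $E$ whose fiber at $\cP$ is one-dimensional.
\end{prop}
\begin{proof}
\emph{Step 1.} Choose a finite-dimensional space of sections of $E\otimes\omega^{(1-n)/2}$ on $U$ which surjects onto the $n$-jets at every point. The vanishing of the Wronskian to second order is a condition of codimension two on an $n$-jet. So a general section has a Wronskian with only simple zeros $y_1,\dots,y_l$. It defines an oper $\chi$ with local system $E$, which satisfies (b) at $S$ and has simple apparent singularities at the $y_a$. Take the corresponding $\Delta$ and $A$, and set
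\[
\cF_E=\Delta\otimes^L_{A\otimes U(\fn_\m)}(\bC_\chi\otimes\psi),\qquad \fn_\m=\mathrm{Lie}\,N_\m .
\]
This is an eigensheaf by Proposition \ref{BD}. We choose the sign of the character so that it lies in $\Wh(Y)$. Up to a shift, its fiber at $\cP$ is $C\otimes_A^L\bC_\chi$, where
\[
C=C_*(\g_{out},\mathbb M_\psi),\qquad \mathbb M_\psi=\mathbb M\otimes_{U(\fn_\m)}\psi,\qquad\g_{out}=\Gamma(U',\mathcal End\,\cP).
\]
We will show that $C$ is a free $A$-module of rank one, placed in one degree.

\emph{Step 2.} Near $y_a$ write $v_i=r_{i,a}t^{-1}+c_{i,a}+O(t)$. Then $r_{1,a}=-1$. Evaluate $t\theta u=0$ and its derivative at $t=0$. This gives two linear relations among $u(0),\dots,u^{(n-1)}(0)$, which must be proportional. So there is $p_a\in A$ with
\begin{equation}\label{rec}
r_{i+1,a}+c_{i,a}=p_ar_{i,a}\quad(1\leq i\leq n),\qquad r_{n+1,a}=0.
\end{equation}
In particular $p_a=-r_{2,a}-c_{1,a}$ and $p_a^n+c_{1,a}p_a^{n-1}+\dots+c_{n,a}=0$.

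Fix $x\in S$. Choose Laurent coefficients $h_{i,\alpha}$ of $v_i$ at $x$ whose analogues for sections of $L^i$ form a basis of $H^0(L^i)^*$. Every Laurent coefficient of $v_i$, at any point, is an affine function of the $h_{j,\alpha}$ and $r_{j,a}$ with $j\leq i$. Give $h_{i,\alpha}$ degree $i$ and $p_a$ degree $1$. By \eqref{rec} and induction on $i$, each $r_{i,a}$ is a polynomial of degree at most $i-1$ in the $h$'s and $p$'s. Hence $c_{i,a}$ is a linear form in the $h_{i,\alpha}$ modulo terms of lower degree. It follows that $A$ is spanned over $\bC[h]$ by the $n^l$ monomials
\begin{equation}\label{mon}
p_1^{i_1}\cdots p_l^{i_l},\qquad 0\leq i_a<n.
\end{equation}

\emph{Step 3.} Write $\mathcal End\,\cP=\fb^-\oplus\fn$ for the triangular decomposition, and $\fb$ for the upper triangular part. The entries of height $s$ are sections of $L^s$. The module $\mathbb M_\psi$ is induced from $\psi\otimes V$, where $V=\bigotimes_aV^{\lambda_a}$. The inducing subalgebra $\fk$ consists of the sections of $\fn\oplus\fb^-(-\m)$ on the formal discs at the marked points. Thus $\g_{out}\cap\fk=\fn_X:=H^0(\fn)$, and the quotient of the loop algebra by $\g_{out}+\fk$ is $H^1(\fb^-(-\m))=H^0(\fb\otimes L)^*$. The character $\psi$ is the residue pairing with the Higgs field $f$ whose entries of height $-1$ are equal to $1$ and whose other entries vanish.

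Give $C$ the Kazhdan filtration $C_{\leq j}$. Here a Lie algebra element of height $s$ has degree $1-s$, and a weight vector of $V$ of height $s$ has degree $-s$. The associated graded complex is a Koszul complex, with homology
\[
E^1=\cO\big(f+H^0(\fb\otimes L)\big)\otimes V\otimes\Lambda^*\fn_X .
\]
The degrees that occur in $E^1$ are bounded below. Each $C_{\leq j}$ also has the PBW filtration, which is bounded below and gives the same Koszul complex with $f$ replaced by $0$. So $C_{\leq j}$ is acyclic for $j\ll0$, and the spectral sequence converges (compare \cite{Ra}).

The subcomplex $C_*(\fn_X,\mathbb M_\psi)$ surjects onto $E^1$. Since $\psi$ vanishes on $\fn_X$, the next differential is therefore the Chevalley differential of $\fn_X$. By Kostant's theorem, $f+H^0(\fb\otimes L)$ is the product of the unipotent group $\exp\fn_X$ with the slice of companion matrices, and the slice is $\Hitch$. So $E^2=\cO(\Hitch)\otimes V$, placed in the single degree $\dim\fn_X$. Thus $C$ has one homology module $B$, and $\mathrm{gr}\,B=\cO(\Hitch)\otimes V$.

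By (a), the $h_{i,\alpha}$ act on $\mathrm{gr}\,B$ as the coordinates of $\Hitch$. The quadratic Segal--Sugawara formula shows that $p_a$ sends $v\in V^{\lambda_a}$ to $\pm\sum_{i,j}(E_{ij}t^{-1})E_{ji}v$, plus constant multiples of $(\mathrm{Id}\cdot t^{-1})v$ and of $v$. So it has degree one. On $\mathrm{gr}\,B$ it acts on the $a$-th factor of $V$ as $\pm\phi(y_a)$ plus a scalar function, where $\phi$ is the companion matrix. A companion matrix and its transpose have constant cyclic vectors. Hence there is $b\in B$ whose images under the monomials \eqref{mon} form a basis of $B$ over $\bC[h]$. By Step 2, the map $A\to B$, $u\mapsto ub$, is bijective.
\end{proof}

\section{Whittaker coefficients}\label{s2}

\subsection{}\label{four}
For $1\leq r\leq n$, let $Y_r'$ classify $\cM\in Y_r$ with a map $s:L^{r-1}\to\cM$ whose restriction to $\m$ is the inclusion of the first summand of $\cP_r$. Such a map is injective. Write $\pi:Y'_r\to Y_r$ for the projection, and $Y'=Y_n'$. The unipotent group acts on $Y_r'$, so $\Wh(Y'_r)$ is defined. The functors $H$ and $\tau$ are defined on $Y_r'$ by carrying $s$ along, and they commute with $\pi^!$.

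Define $\tilde Y_r$ and $\tilde Y'_r$ in the same way, using coherent sheaves of generic rank $r$ that are locally free near $S$. Then $\tilde Y_0=\Coh$ is the stack of torsion sheaves on $U$, and $\tilde Y_1'$ is a vector bundle over it.

\begin{lemma}\label{fl}
For $r\geq2$, Fourier transform over $\tilde Y_{r-1}$ is an equivalence $\Wh(\tilde Y_r')\simeq\Wh(\tilde Y'_{r-1})$. It is t-exact up to a shift.
\end{lemma}
\begin{proof}
The map $(\cM,s)\mapsto\cM_1=\cM/s$ makes $\tilde Y'_r$ the vector stack over $\tilde Y_{r-1}$ attached to the complex $\Hom(\cM_1,L^{r-1}(-\m))[1]$. By Serre duality, the dual cone is the space of all maps $s_1:L^{r-2}\to\cM_1$. The first row of the unipotent group acts on $\tilde Y_r'$ by translations, and an element $u$ of this row pairs with $s_1$ to give $\mathrm{Res}(u\circ s_1|_\m)$. So equivariance against $\psi$ for the first row corresponds to being supported where $s_1|_\m$ is the standard inclusion, that is, on $\tilde Y'_{r-1}$. The rest of the group is the unipotent group of rank $r-1$, and it acts compatibly on both sides.
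\end{proof}

\subsection{}\label{std}
Let $\mu=(\mu_1\leq\dots\leq\mu_n)$ be a chain of effective divisors on $U$ of total degree $d$. Let $B_\mu$ classify $\cM\in Y^d$ with a complete flag whose $i$-th subquotient is identified with $L^{n-i}(\mu_i)$, compatibly with the level structure. The classes of the consecutive extensions map to $H^1(\omega)$, and their sum is a function on $B_\mu$. Let $\exp_\mu$ be the associated exponential $D$-module, and $p_\mu:B_\mu\to Y'^d$ the projection. Put
\[
W_{\mu,!}=p_{\mu!}\exp_\mu,\qquad W_{\mu,*}=p_{\mu*}\exp_\mu,\qquad \Psi=\Hom(W_{0,!},-).
\]
The group $N_\m$ acts transitively on $B_0$, because $H^1(L^i)=0$ for $i\geq1$. So $\Psi$ is a shift of the fiber at $\cP$. We also write $\Psi$ for $\Psi\pi^!$, and we shift $\cF_E$ so that $\Psi(\cF_E)$ is in degree $0$.

Consider the locus in $Y'_n$ where the divisor of zeros of $s$ equals $\mu_1$. The proof of Lemma \ref{fl}, applied to $L^{n-1}(\mu_1)\subset\cM$, identifies Whittaker sheaves on this locus with those on the closed locus of $Y'_{n-1}$ where the section vanishes on $\mu_1$. Repeating this, and fixing $\mu_2,\dots,\mu_n$ in turn, we end with a point. By base change, $W_{\mu,!}$ and $W_{\mu,*}$ are obtained from that point by alternating inverse Fourier transforms with $!$-extensions and $*$-extensions respectively. This has two consequences.
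\begin{enumerate}
\item[(i)] $\Hom(W_{\nu,!},W_{\mu,*})$ is one-dimensional if $\nu=\mu$, and zero otherwise.
\item[(ii)] If $\Hom(W_{\mu,!},\cG)=0$ for all $\mu$ over all fields, then $\cG=0$. If this holds for all $\mu$ with $\mu_1\neq0$, then $\cG$ has zero fibers wherever $s$ has a zero.
\end{enumerate}

\subsection{}
Let $\widetilde\Coh{}^d$ be the stack of torsion sheaves of length $d$ with a complete flag. The map $\rho:\widetilde\Coh{}^d\to\Coh^d$ is proper and small, and $\sigma:\widetilde\Coh{}^d\to U^d$ is smooth. Laumon's functor \cite{La1} is
\[
\mathrm{Spr}:\cR_d\to\D(\Coh^d),\qquad \cK\mapsto(\rho_*\sigma^*\cK)^{\Sigma_d}.
\]
Define $a_n:\cR_d\to\Wh(Y'^d)$ as follows: apply $\mathrm{Spr}$, take the $*$-pullback to $\tilde Y_1'$, apply the $n-1$ Fourier transforms, and restrict to the open substack $Y'$.

The right adjoint of each step is a composition of $!$-pullbacks, exponential twists and direct images. By base change, the right adjoint of $a_n$ integrates over the chains $\cM_0\subset\dots\subset\cM_d$ of simple modifications with $\cM_0\in B_0$. With a suitable shift in the definition of $a_n$, this right adjoint is therefore
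\[
b=(\Psi\otimes\mathrm{id})\circ H^d .
\]
In particular it is continuous.

A point of $U^d$, together with an irreducible representation of its stabilizer in $\Sigma_d$, gives a skyscraper in $\cR_d$. The representation is a collection of partitions, one at each point of $U$ involved. The collections whose partitions have at most $n$ rows correspond to chains $\mu$: the partition at $z$ lists the multiplicities of $z$ in $\mu_n,\dots,\mu_1$. Write $\delta_\mu$ for this skyscraper. Let $\cR_d^{\leq n}\subset\cR_d$ consist of the objects whose fibers involve only such partitions. It is generated by the $\delta_\mu$, and it contains $E^{\boxtimes d}$ if $E$ has rank at most $n$.

\begin{prop}\label{SW}
The functor $b$ is an equivalence $\Wh(Y'^d)\to\cR_d^{\leq n}$, with inverse $a_n$.
\end{prop}
\begin{proof}
Let $Z$ classify pairs $\cM_0\subset\cM$, with $\cM_0\in B_0$ and $\cM\in Y^d$, and let $Y'^d\xleftarrow{p}Z\xrightarrow{q}\Coh^d$ be the projections. The map $q$ is smooth. For holonomic $\cK$ we have, up to shifts,
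\[
a_n(\cK)\simeq p_!(q^*\mathrm{Spr}\,\cK\otimes\exp_0)\simeq p_*(q^*\mathrm{Spr}\,\cK\otimes\exp_0),
\]
because the two versions of the Fourier transform agree. If $\cK$ is a skyscraper, $\mathrm{Spr}\,\cK$ is the intersection cohomology sheaf of the torsion sheaf of the corresponding type. The quotient $\cM/\cM_0$ is locally generated by $n$ elements. So $a_n(\cK)=0$ if some partition has more than $n$ rows, and by adjunction $b$ lands in $\cR_d^{\leq n}$.

Now let $\cK=\delta_\mu$. The map $p$ factors through the stack of bundles $\cM$ with a flag whose subquotients are generically identified with the $L^{n-i}$. We first integrate over the sublattices $\cM_0$ compatible with a given flag. This is a local calculation at points of $U$, so the level structure plays no role in it. The geometric Casselman--Shalika formula (\cite{Ng,FGV1}, and \cite[\S4]{FGV2} in this form) says that the result is $\exp_\mu$ on $B_\mu$, extended both by $!$ and by $*$. Hence, up to shifts,
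\begin{equation}\label{CS}
W_{\mu,!}\simeq a_n(\delta_\mu)\simeq W_{\mu,*}.
\end{equation}

By (i), the map $\Hom(\delta_\nu,\delta_\mu)\to\Hom(a_n\delta_\nu,a_n\delta_\mu)$ is an isomorphism for all $\nu$ and $\mu$. So the unit $\delta_\mu\to ba_n\delta_\mu$ is an isomorphism on all fibers. By continuity, the unit is an isomorphism on $\cR_d^{\leq n}$. By (ii) and \eqref{CS}, $b$ is conservative.
\end{proof}

\subsection{}
Call a vector bundle $\cM$ of any rank \emph{positive} if it has no nonzero map to $L^i$ for $0\leq i\leq n$. Quotient bundles of positive bundles are positive. The positive locus $Y^d_+\subset Y^d$ is open and quasi-compact. Any quasi-compact open substack of $Y$ is carried into the positive locus by a high power of $\cM\mapsto\cM(z_0)$. By Serre duality, $\pi$ is an affine space bundle over $Y^d_+$, so $\pi^!$ is fully faithful there. Put
\[
c_d=b\pi^!=(\Psi\otimes\mathrm{id})H^d:\Wh(Y^d)\to\cR_d .
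\]
Proposition \ref{SW} and base change give the following.

\begin{cor}\label{ff}
Let $\cF,\cF'\in\Wh(Y^d)$, and suppose that $\cF'$ is $*$-extended from $Y^d_+$. Then $\Hom(\cF,\cF')=\Hom(c_d\cF,c_d\cF')$.
\end{cor}

\section{Hecke eigensheaves}\label{s3}

\subsection{Proof of Theorem \ref{eigen}, parts (1) and (2)}
If $E$ is bounded, Proposition \ref{exist} gives a nonzero eigensheaf. Suppose that $E$ is not bounded, and let $M\subset E$ be a minimal unbounded subobject. Then $M$ has a unique simple quotient, which is unbounded, and this remains true over any field. By Corollary \ref{van}, $\Av^d_M=0$ for $d\gg0$. On an eigensheaf $\cF$ with eigenvalue $E$, this functor is the tensor product with the nonzero complex $\Sym^d\Hom(M,E)$. So $\cF=0$. This proves (1).

Let $\cF\in\Wh(Y)$ be an eigensheaf with bounded eigenvalue $E$. The Hecke property gives $c_d\cF\simeq\Psi(\cF)\otimes E^{\boxtimes d}$. By Proposition \ref{SW},
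\begin{equation}\label{laumon}
\pi^!\cF|_{Y'^d}\simeq\Psi(\cF)\otimes a_n(E^{\boxtimes d}).
\end{equation}
Applying this to $\cF$ and to $\cF_E$, we obtain isomorphisms $u_d:\cF\simeq\Psi(\cF)\otimes\cF_E$ over $Y^d_+$.

The functor $b$ in degree $d+n$ is $H^n$ followed by the functor $b$ in degree $d$. So $\tau$ carries $u_{d+n}$ to a map that restricts to $u_d$, up to homotopy. Transporting all the $u_{d+in}$ to $Y^d$, we get compatible isomorphisms on an increasing sequence of open substacks that exhausts $Y^d$. By the Milnor exact sequence they come from an isomorphism on $Y^d$. This applies to every $d\in\mathbb Z$.

Since $\rho$ is small, $\mathrm{Spr}(E^{\boxtimes d})$ is a holonomic module in one degree, and it is irreducible if $E$ is \cite{La1}. The other steps in $a_n$ are t-exact up to a shift, and they send an irreducible module to an irreducible module or to zero. By \eqref{laumon}, the same properties hold for $\cF_E$ on each $Y^d_+$. Using $\tau$, they hold on each $Y^d$. Also $\cF_E$ is nonzero on each $Y^d$, because $c_d\cF_E\neq0$ for $d\geq0$. This proves (2) and the irreducibility in (3).\qed

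\subsection{Cuspidality}\label{ct}
Let $0<r<n$. Consider the stack of pairs $\cM_1\subset\cM$, where $\cM\in Y$ and $\cM_1$ is a subbundle that restricts on $\m$ to the sum of the first $r$ summands of $\cP$. After trivializing $L|_\m$, it maps to $Y_r\times Y_{n-r}$. The fiber over $(\cM_1,\cM_2)$ is the vector stack attached to $\Hom(\cM_2,\cM_1(-\m))[1]$. Pull back along the action map $G_\m\times Y\to Y$, and then pull and push along this correspondence. We obtain the constant term
\[
\CT_r:\D(Y)\to\D(G_\m\times Y_r\times Y_{n-r}).
\]
An object is \emph{cuspidal} if it is killed by all the $\CT_r$.

Stratify a modification of $\cM$ by the length of the modification that it induces on $\cM_1$. This shows that $\CT_r\circ H$ is an extension of shifts of $(H\otimes\mathrm{id})\CT_r$ and $(\mathrm{id}\otimes H)\CT_r$. It also shows that $\CT_r\circ\Av_M^d$ has a finite filtration whose subquotients are shifts of
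\begin{equation}\label{filt}
(\Av_M^{d_1}\otimes\Av_M^{d_2})\circ\CT_r,\qquad d_1+d_2=d.
\end{equation}
This is \cite[\S9]{FGV2}. The modifications take place in $U$, so the proof there is unaffected by level structures. In particular $H$, $\Av^d_M$ and $\tau^{\pm1}$ preserve cuspidality.

We can now finish the proof of Theorem \ref{eigen}(3), following \emph{loc.\ cit.} Let $E$ be irreducible of rank $n$. By Corollary \ref{van}, $\Av_E^d$ vanishes on $\D(Y_r)$ for all $r<n$ and $d\gg0$. By \eqref{filt}, for $d\gg0$ we get
\[
\CT_r(\cF_E)\otimes\Sym^d\Hom(E,E)=\CT_r\Av_E^d(\cF_E)=0 .
\]
So $\cF_E$ is cuspidal.\qed

\begin{lemma}\label{supp}
There is $d_0>e$ such that for $d\geq d_0$ every cuspidal object on $Y^d$ is $*$-extended from $Y^d_+$.
\end{lemma}
\begin{proof}
Suppose two consecutive Harder--Narasimhan slopes of $\cM$ differ by more than $\deg L$. Let $\cM_1\subset\cM$ be the corresponding step, with quotient $\cM_2$. Then $\Ext^1(\cM_2,\cM_1(-\m))=0$ by Serre duality. So the fiber of $\cF$ at $\cM$ is a shift of a fiber of a constant term, and it vanishes if $\cF$ is cuspidal. The remaining bundles are positive when $d$ is large.
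\end{proof}

\section{Proof of the Main Theorem}\label{s4}

\subsection{}
We begin with a remark on families.

\begin{lemma}\label{spec}
In a family of local systems on $U$, boundedness and reducibility are preserved under specialization.
\end{lemma}
\begin{proof}
We may work over a discrete valuation ring $R$. A proper nonzero subobject of the generic fiber saturates to a subobject with $R$-flat quotient. Both are then families of local systems, so the special fiber is reducible.

If the generic fiber is bounded, extend it to $X$ with poles bounded by $\m$, and glue this extension to the given family on $U_R$. We get a bundle on the regular surface $X_R$ minus finitely many closed points. It extends to $X_R$, and the bound on the poles persists.
\end{proof}

The scalar automorphisms of local systems give a decomposition $\IndCoh(\LS)_\irr=\prod_d\cQ^d$, where scalars act on $\cQ^d$ with weight $-d$. For a smooth variety $T$ with a map $f:T\to\LS$, let $\QCoh(T)_\irr$ consist of the objects whose fibers at reducible points vanish. By Lemma \ref{spec}, $f^!$ maps $\cQ^d$ to $\QCoh(T)_\irr$.

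Let $\cC^\irr$ and $\cC^\red$ be the subcategories of $\Wh(Y)$ generated by the objects $\cF_E|_{Y^d}$, where $E$ runs over the irreducible, respectively reducible, bounded local systems of rank $n$ over all fields. Both are stable under $\tau^{\pm1}$. By Theorem \ref{eigen}, $\cC^\irr\subset\Wh(Y)_\cusp$. Let $\cR_d^\irr\subset\cR_d$ be generated by the $E^{\boxtimes d}$ with $E$ irreducible and bounded of rank $n$. By Corollary \ref{ff} and Lemma \ref{supp},
\begin{equation}\label{cd}
c_d:\cC^\irr\cap\Wh(Y^d)\xrightarrow{\ \sim\ }\cR_d^\irr\qquad(d\geq d_0).
\end{equation}

\subsection{Construction of $\bL$}
For a family $\cE_T$ over $T$ and $\cK\in\cR_d$, put
\[
\ell_T(\cK)=\Hom_{\cD_{U^d}\boxtimes\cO_T}(\cE_T^{\boxtimes d},\cK\boxtimes\cO_T)^{\Sigma_d}\in\QCoh(T).
\]
This functor is continuous and commutes with base change. So the objects $\ell_T(\cK)\otimes\omega_T$, with $\omega_T$ the dualizing complex, define $\ell(\cK)\in\IndCoh(\LS)$. The fiber of $\ell(E^{\boxtimes d})$ at $E'$ is $\Sym^d\Hom(E',E)$. If $E$ is irreducible and $d>e$, it vanishes unless $E'\simeq E$. Hence $\ell$ maps $\cR_d^\irr$ to $\cQ^d$. For $d\geq d_0$ define
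\[
\bL_d=\ell\circ c_d:\cC^\irr\cap\Wh(Y^d)\to\cQ^d .
\]

We have $c_{d+1}=(c_d\otimes\mathrm{id})H$. Restriction from $\Sigma_{d+1}$ to $\Sigma_d$, followed by evaluation in the last variable, gives a natural map
\begin{equation}\label{hecke}
\cE\otimes\bL_{d+1}(\cF)\to(\bL_d\otimes\mathrm{id})(H\cF).
\end{equation}
Its iterates are equivariant by construction. To see that it is an isomorphism, it is enough to take $\cF=\cF_E$ and to look at the fiber at $E$. We have $\Hom(E,E)\simeq k\,u\oplus H^1[-1]$, where $u$ is the identity. On cohomology, \eqref{hecke} is the identity of $E$ tensored with
\[
\partial/\partial u:\ \bigoplus_iu^{d+1-i}\Lambda^iH^1\to\bigoplus_iu^{d-i}\Lambda^iH^1 .
\]
This is bijective, because $d\geq\dim H^1$.

Iterate \eqref{hecke} $n$ times and take the sign component at $(z_0,\dots,z_0)$. We get $\det\cE_{z_0}\otimes\bL_{d+n}\simeq\bL_d\circ\tau$. We use this formula to define $\bL_d$ for all $d\in\mathbb Z$. The result is a functor
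\[
\bL:\cC^\irr\to\IndCoh(\LS)_\irr .
\]
It has the Hecke property of Theorem \ref{main}, since $\tau$ commutes with $H$.

\subsection{}
For a smooth variety $T$ with a map $f:T\to\LS$, define
\[
\gamma:\QCoh(T)\to\cR_d,\qquad\gamma(\cG)=R\Gamma(T,\cG\otimes\cE_T^{\boxtimes d}).
\]
It sends the skyscraper at a point $t$ to $\cE_t^{\boxtimes d}$. So it maps $\QCoh(T)_\irr$ to $\cR_d^\irr$. The Main Theorem follows from the next two propositions.

\begin{prop}\label{adj}
Let $E$ be a bounded local system of rank $n$ over a field. There are a smooth variety $T$ and a map $f:T\to\LS$, whose generic fiber becomes $E$ after extension of scalars, such that the following holds for $d\gg0$.
\begin{enumerate}
\item For $\cG\in\QCoh(T)$ and $\cK\in\cR_d^\irr$ there is a natural isomorphism
\[
\Hom(\gamma\cG,\cK)\simeq\Hom(\cG,f^!\ell\cK).
\]
\item For $\cG\in\QCoh(T)_\irr$ and $\cG'\in\cQ^d$, the unit $\cG\to f^!\ell\gamma\cG$ given by (1) induces an isomorphism
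\[
\Hom(\ell\gamma\cG,\cG')\simeq\Hom(\cG,f^!\cG').
\]
\end{enumerate}
\end{prop}

\begin{prop}\label{all}
We have $\cC^\irr=\Wh(Y)_\cusp$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E$ be irreducible. Take $T$ as in Proposition \ref{adj}, and let $\cG$ be the skyscraper with $\gamma\cG=E^{\boxtimes d}$. By (1) and (2), $\ell$ induces an isomorphism
\[
\Hom(E^{\boxtimes d},\cK)\simeq\Hom(\ell E^{\boxtimes d},\ell\cK)
\]
for $\cK\in\cR_d^\irr$ and $d\gg0$. By \eqref{cd}, $\bL$ induces an isomorphism on maps out of $\cF_E|_{Y^d}$ for $d\gg0$. Using $\tau$, this holds for all $d$. These objects generate $\cC^\irr$, so $\bL$ is fully faithful.

Its image is closed under colimits. Let $\cG'\in\cQ^d$ be right orthogonal to the image. Given $E$ and $T$ as above, we may twist by a power of $\det\cE_{z_0}$ and assume that $d$ is large. Then (2), with $\cG=f^!\cG'$, gives $f^!\cG'=0$. So all fibers of $\cG'$ vanish, and $\cG'=0$. Hence $\bL$ is an equivalence. Proposition \ref{all} identifies its source with $\Wh(Y)_\cusp$.
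\end{proof}

\section{Proof of Proposition \ref{adj}}\label{s5}

\subsection{}
Write $\cD_U$ also for the ring of global differential operators on $U$. We first compactify the family.

\begin{lemma}\label{comp}
There are a smooth projective variety $\bar T$, a dense open subset $T$, and a coherent $\cD_U\boxtimes\cO_{\bar T}$-module $\bar\cE$, flat over $\bar T$, with the following properties.
\begin{enumerate}
\item Over $T$, $\bar\cE$ is a family of bounded local systems of rank $n$, whose generic fiber becomes $E$ after extension of scalars.
\item For $t\notin T$, the fiber $\bar\cE_t$ is a quotient of $\cD_U/\cD_U\theta_t$. Here $\theta_t$ is a nonzero operator of order less than $n$, taken from a fixed finite-dimensional space of operators.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a section $v$ of $E$ that is cyclic at the generic point of $U$. Then $E/\cD_Uv$ is an $\cO$-coherent torsion $D$-module, so it is zero. Choose an operator $\theta$ of order $n$ that kills $v$. These data are defined over a finitely generated field $K$.

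Filter $\cD_U$ by finite-dimensional subspaces $F_i$ so that the associated graded ring is commutative and finitely generated. For example, give degree one to generators of $\cO(U)$ and a large degree to generators of the vector fields. The Rees algebra is then strongly noetherian. By Artin and Zhang \cite{AZ}, its flat graded quotient modules with a given Hilbert series are represented by a projective scheme. The Rees module of $E=\cD_Uv$ is a $K$-point of such a scheme. Let $\bar T$ be a smooth projective model of $K$ on which this point and the point $[\theta]\in\mathbb P(F_i)$ extend to morphisms. Setting the Rees parameter equal to $1$, we obtain a cyclic module $\bar\cE$. It is a filtered colimit of vector bundles on $\bar T$, so it is flat. Its generator is killed by $\theta$. Let $T$ be the locus where $\theta_t$ has order $n$. Then (2) holds.

There is a dense open subset $T_0\subset T$ over which $\bar\cE$ is a family of local systems. Let $\Omega\subset T\times U$ be the union of $T_0\times U$ and the locus where the leading coefficient of $\theta$ is invertible. On $\Omega$ the module $\bar\cE$ is $\cO$-coherent. It is flat over $T$, and its fibers carry connections, so it is locally free of rank $n$ there. The complement of $\Omega$ has codimension at least two. By flatness, $\bar\cE|_{T\times U}$ embeds in the direct image of $\bar\cE|_\Omega$, which is $\cO$-coherent. So $\bar\cE$ is $\cO$-coherent on all of $T\times U$, hence locally free. The fibers are bounded by Lemma \ref{spec}.
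\end{proof}

\subsection{Proof of (1)}
The module $\bar\cE^{\boxtimes d}$ is a perfect complex over $\cD_{U^d}\boxtimes\cO_{\bar T}$. Define $\bar\gamma$ and $\ell_{\bar T}$ by the same formulas as before. By Serre duality on $\bar T$, the functor $\omega_{\bar T}\otimes\ell_{\bar T}$ is right adjoint to $\bar\gamma$. Let $j:T\to\bar T$ be the embedding. Then $\gamma=\bar\gamma j_*$. So it is enough to show that $\ell_{\bar T}\cK$ is $*$-extended from $T$, for $d\gg0$ and $\cK\in\cR_d^\irr$.

We may take $\cK=E'^{\boxtimes d}$, with $E'$ irreducible and bounded of rank $n$. By flatness, the fiber of $\ell_{\bar T}\cK$ at $t\notin T$ is $\Sym^d\Hom(\bar\cE_t,E')$. The module $\cD_U/\cD_U\theta_t$ is holonomic of generic rank less than $n$. So none of its subquotients has a nonzero map to $E'$. The ring $\cD_U$ has global dimension one. Hence $\Hom(\bar\cE_t,E')$ lies in degree $1$, the operator $\theta_t$ is injective on $\Gamma(U,E')$, and
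\[
\Ext^1(\bar\cE_t,E')\subset\Ext^1(\cD_U/\cD_U\theta_t,E')=\Gamma(U,E')/\theta_t\Gamma(U,E').
\]

Extend $E'$ to a bundle $\mathcal V$ on $X$ with poles bounded by $\m$. There is a constant $c$, independent of $t$, $E'$ and $i$, such that $\theta_t$ maps $H^0(\mathcal V(i\m))$ into $H^0(\mathcal V((i+c)\m))$. For $i\gg0$ the cokernel of this injection has dimension $cn\deg\m$. Passing to the colimit over $i$, we get $\dim\Ext^1(\bar\cE_t,E')\leq cn\deg\m$. So for $d>cn\deg\m$ all the fibers of $\ell_{\bar T}\cK$ outside $T$ vanish.\qed

\subsection{Proof of (2)}
Let $\mathbf P$ be the prestack that classifies a point $t\in\bar T$, a family $\cE'$ in $\LS$, a line bundle $\mathcal N$ on the base, and a horizontal map
\[
\varphi:\bar\cE_t\otimes\mathcal N\to\cE'
\]
which is nonzero at every point of the base. Let $p:\mathbf P\to\LS$ be the projection.

The module $\bar\cE$ is perfect and generated by $v$. So over a test scheme, $\mathbf P$ is cut out by linear equations, in the derived sense, in the product of $\bar T$ with the ind-projective bundle $\mathbb P(\Gamma(U,\cE'))$. Thus $p$ is ind-schematic and ind-proper. It follows that $p^!$ has a left adjoint $p_*$, which satisfies base change \cite[Ch.~3]{GR}.

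Let $\jmath:T\times B\mathbb G_m\to\mathbf P$ be the open locus where $t\in T$ and $\varphi$ is an isomorphism. If $\cE'$ is irreducible, then $\varphi$ is surjective. In that case $t\in T$ by Lemma \ref{comp}(2), and $\varphi$ is an isomorphism. So the complement of $\jmath$ lies over reducible points of $\LS$. Hence $p^!\cG'$ is $*$-extended along $\jmath$ for every $\cG'\in\cQ^d$.

Place $\cG\in\QCoh(T)_\irr$ in weight $-d$ on $T\times B\mathbb G_m$, and put $f_!\cG=p_*\jmath_*\cG$. By base change it lies in $\cQ^d$, and we have just shown that
\[
\Hom(f_!\cG,\cG')=\Hom(\cG,f^!\cG').
\]
So the unit of (1) corresponds to a natural map $\eta:f_!\cG\to\ell\gamma\cG$. We must show that $\eta$ is an isomorphism.

Both sides are continuous in $\cG$ and commute with extension of scalars. So we may assume that $\cG$ is the skyscraper at a rational point $t$ with $E_1=\cE_t$ irreducible, and it is enough to compare the fibers at a rational point $E'$. Both fibers vanish unless $E'\simeq E_1$.

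For this $\cG$, the unit is given by the element $\mathrm{id}^{\otimes d}$ of $\Sym^d\Hom(E_1,E_1)$. The fiber product over $\LS$ of the points $E'$ and $E_1$ is the derived scheme $\mathbf I$ of isomorphisms $E'\to E_1$. It is open in the derived vector space attached to $\Hom(E',E_1)$. By base change, the fiber of $f_!\cG$ at $E'$ is dual to the space of homogeneous functions of degree $d$ on $\mathbf I$. Over $\mathbf I$, the element $\mathrm{id}^{\otimes d}$ becomes the $d$-th power of the universal isomorphism. Therefore the fiber of $\eta$ is dual to the restriction to $\mathbf I$ of polynomials of degree $d$ on $\Hom(E',E_1)$.

For $E'=E_1$, write $H^1=\Ext^1(E_1,E_1)$. The restriction map is the degree $d$ part of the inclusion
\[
k[w]\otimes\Sym\big((H^1)^*[1]\big)\to k[w,w^{-1}]\otimes\Sym\big((H^1)^*[1]\big).
\]
The second factor is an exterior algebra. So this map is bijective in degree $d$ as soon as $d\geq\dim H^1$.\qed

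\section{Generation of the cuspidal category}\label{s6}

In this section we prove Proposition \ref{all}. The main point is that reducible local systems do not contribute to cuspidal objects.

\subsection{}
\begin{lemma}\label{low}
Let $M$ be a bounded local system of rank $r$, with $0<r<n$. Then $a_n(M^{\boxtimes d})$ vanishes over $Y^d_+$.
\end{lemma}
\begin{proof}
For $r\leq i\leq n$ put $K_i=a_i(M^{\boxtimes d})\in\Wh(Y_i'^d)$. We show by induction that for $i>r$ it vanishes over the positive bundles.

Let $i>r$. If $\mu_1\neq0$, one of the partitions attached to $\mu$ has $i$ rows. By Proposition \ref{SW} and \eqref{CS}, $\Hom(W_{\mu,!},K_i)$ is then a shift of $\Hom(\delta_\mu,M^{\boxtimes d})=0$. By \S\ref{std}(ii), $K_i$ has zero fibers wherever $s$ has a zero.

On the remaining locus, $K_i$ is the Fourier transform of $K_{i-1}$ over $Y_{i-1}$. If $\cM$ is positive, so is $\cM/s$. This gives the induction step for $i>r+1$.

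Let $i=r+1$. By \eqref{laumon}, $K_r=\pi^!\cF_M$. So over a point $\cM_1\in Y_r$, the sheaf $K_r$ is invariant under translation by the maps $L^{r-1}\to\cM_1(-\m)$. By Serre duality, its Fourier transform is supported on the classes in $\Ext^1(\cM_1,L^r(-\m))$ that map to zero in $\Ext^1(\cM_1,L^r)$. For such a class $\cM\simeq L^r\oplus\cM_1$, which is not positive.
\end{proof}

\begin{lemma}\label{redv}
Let $d\geq2d_0$, let $\cF\in\Wh(Y^d)$ be cuspidal, and let $E$ be a reducible bounded local system of rank $n$, all defined over the same field. Then $\Hom(E^{\boxtimes d},c_d\cF)=0$, with $\Hom$ taken over that field.
\end{lemma}
\begin{proof}
Write $E$ as an extension of nonzero local systems $E_1$ and $E_2$. Then $E^{\boxtimes d}$ is filtered by the objects induced from $E_1^{\boxtimes d_1}\boxtimes E_2^{\boxtimes d_2}$, with $d_1+d_2=d$. One of the $d_i$ is at least $d_0$; say it is $d_1$. The corresponding term is
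\[
\Hom\big(E_1^{\boxtimes d_1},c_{d_1}\Av^{d_2}_{E_2}\cF\big)=\Hom\big(a_n(E_1^{\boxtimes d_1}),\pi^!\Av_{E_2}^{d_2}\cF\big).
\]
The object $\Av_{E_2}^{d_2}\cF$ is cuspidal. By Lemma \ref{supp} it is $*$-extended from $Y^{d_1}_+$. So this term vanishes by Lemma \ref{low}.
\end{proof}

\subsection{}
\begin{lemma}\label{det}
Let $d\geq d_0$ and let $\cF\in\Wh(Y^d)$ be cuspidal and nonzero. Then there is a bounded $E$ of rank $n$ over some field $k$ with $\Hom(E^{\boxtimes d},c_d\cF\otimes k)\neq0$, where $\Hom$ is taken over $k$.
\end{lemma}
\begin{proof}
Consider the continuous functional on $\D(Y)$ given by
\[
\langle\cF',\cF\rangle=C_{dR}\big(Y^d_+,\cF'\overset{!}{\otimes}\cF\big).
\]
It is nonzero on the direct image of some point of $Y_+^d$. By Proposition \ref{gen}, it is nonzero on some eigensheaf $\cF'$ with bounded eigenvalue. Write this eigenvalue as $E^*$. Averaging $\cF'$ with respect to $(N_\m,-\psi)$ preserves the Hecke property and changes the pairing only by a shift.

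Theorem \ref{eigen} holds equally for $-\psi$. The Verdier dual $\mathbb D\cF_E$ is, after a shift, a nonzero eigensheaf for $-\psi$ with eigenvalue $E^*$. So $\cF'$ and $\mathbb D\cF_E$ are nonzero multiples of the same object, and $\langle\mathbb D\cF_E,\cF\rangle\neq0$. Since $\cF_E$ is holonomic and $\cF$ is $*$-extended from $Y^d_+$, this pairing is $\Hom(\cF_E,\cF\otimes k)$, taken over $k$. Now apply Corollary \ref{ff}.
\end{proof}

\subsection{Proof of Proposition \ref{all}}
We first show that $\Hom(\cC^\red,\cC^\irr)=0$. Let $E$ be reducible, and take $T$ as in Proposition \ref{adj}. By Lemma \ref{spec}, all its points are reducible, so $f^!\ell$ vanishes on $\cR_d^\irr$. By Proposition \ref{adj}(1) and Corollary \ref{ff}, we have $\Hom(\cF_E|_{Y^d},\cC^\irr)=0$ for $d\gg0$. Using $\tau$, this holds for all $d$.

It follows that the objects $\cF$ admitting an exact triangle
\[
\cF^\red\to\cF\to\cF^\irr,\qquad\cF^\red\in\cC^\red,\quad\cF^\irr\in\cC^\irr,
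\]
form a subcategory closed under colimits. It contains all the $\cF_E|_{Y^d}$.

Now let $\cF\in\Wh(Y^d)$ be cuspidal. Using $\tau$, we may assume $d\geq2d_0$. By Lemma \ref{supp} and Proposition \ref{gen}, $\cF$ lies in the subcategory generated by components of eigensheaves. Averaging with respect to $(N_\m,\psi)$, we may take these eigensheaves in $\Wh(Y)$. By Theorem \ref{eigen} they are multiples of the $\cF_E$. So $\cF$ admits a triangle as above. Since $\cF^\irr$ is cuspidal, so is $\cF^\red$.

Let $E$ be bounded of rank $n$ over a field $k$. We claim that $\Hom(E^{\boxtimes d},c_d\cF^\red\otimes k)=0$, with $\Hom$ taken over $k$. If $E$ is reducible, this is Lemma \ref{redv}. If $E$ is irreducible, the functor in question is continuous. It kills the generators of $\cC^\red$ by \eqref{sym}, because $E$ has no nonzero map to a reducible local system of rank $n$ and $d>e$. This proves the claim. By Lemma \ref{det}, $\cF^\red=0$, so $\cF\in\cC^\irr$.\qed

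\begin{thebibliography}{FGV2}
\bibitem[AZ]{AZ} M. Artin, J. J. Zhang, \emph{Abstract Hilbert schemes}, Algebr. Represent. Theory 4 (2001).
\bibitem[BD]{BD} A. Beilinson, V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.
\bibitem[Be]{Be} D. Beraldo, \emph{On the extended Whittaker category}, Selecta Math. 25 (2019).
\bibitem[CF]{CF} T.-H. Chen, G. Fortuna, \emph{Twisted global section functor for $D$-modules on affine Grassmannian}, preprint, 2012.
\bibitem[De]{De} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163.
\bibitem[DG]{DG} V. Drinfeld, D. Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. 23 (2013).
\bibitem[Fa]{Fa} J. F\ae rgeman, \emph{Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands}, arXiv:2405.18268.
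\bibitem[Fr]{Fr} E. Frenkel, \emph{Ramifications of the geometric Langlands program}, arXiv:math/0611294.
\bibitem[FG1]{FG1} E. Frenkel, D. Gaitsgory, \emph{Local geometric Langlands correspondence and affine Kac-Moody algebras}, arXiv:math/0508382.
\bibitem[FG2]{FG2} E. Frenkel, D. Gaitsgory, \emph{Weyl modules and opers without monodromy}, arXiv:0706.3725.
\bibitem[FGV1]{FGV1} E. Frenkel, D. Gaitsgory, K. Vilonen, \emph{Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. 153 (2001).
\bibitem[FGV2]{FGV2} E. Frenkel, D. Gaitsgory, K. Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).
\bibitem[Ga]{Ga} D. Gaitsgory, \emph{A generalized vanishing conjecture}, notes, 2010.
\bibitem[GLC]{GLC} D. Gaitsgory, S. Raskin et al., \emph{Proof of the geometric Langlands conjecture I--V}, arXiv:2405.03599, 2405.03648, 2409.07051, 2409.08670, 2409.09856.
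\bibitem[GR]{GR} D. Gaitsgory, N. Rozenblyum, \emph{A study in derived algebraic geometry, Vol. II}, Math. Surveys Monogr. 221.
\bibitem[Gi]{Gi} V. Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. 109 (2001).
\bibitem[He]{He} J. Heinloth, \emph{Coherent sheaves with parabolic structure and construction of Hecke eigensheaves for some ramified local systems}, arXiv:math/0302210.
\bibitem[HNY]{HNY} J. Heinloth, B. C. Ng\^o, Z. Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. 177 (2013).
\bibitem[KY]{KY} M. Kamgarpour, L. Yi, \emph{Geometric Langlands for hypergeometric sheaves}, arXiv:2006.10870.
\bibitem[La1]{La1} G. Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. 54 (1987).
\bibitem[La2]{La2} G. Laumon, \emph{Transformation de Fourier g\'en\'eralis\'ee}, preprint, 1996.
\bibitem[Ly]{Ly} S. Lysenko, \emph{Local geometrized Rankin--Selberg method for $GL(n)$}, Duke Math. J. 111 (2002).
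\bibitem[Ne]{Ne} A. Neeman, \emph{The chromatic tower for $D(R)$}, Topology 31 (1992).
\bibitem[Ng]{Ng} B. C. Ng\^o, \emph{Preuve d'une conjecture de Frenkel--Gaitsgory--Kazhdan--Vilonen pour les groupes lin\'eaires g\'en\'eraux}, Israel J. Math. 120 (2000).
\bibitem[OA]{OA} OpenAI, \emph{Tame Hecke eigensheaves with several marked points}, preprint, 2026, \url{https://github.com/openai/math}.
\bibitem[Ra]{Ra} S. Raskin, \emph{$\mathcal W$-algebras and Whittaker categories}, arXiv:1611.04937.
\bibitem[RY]{RY} S. Raskin, D. Yang, \emph{Affine Beilinson-Bernstein localization at the critical level}, arXiv:2203.13885.
\bibitem[Zh]{Zh} X. Zhu, \emph{Frenkel-Gross' irregular connection and Heinloth-Ng\^o-Yun's are the same}, arXiv:1210.2680.
\end{thebibliography}
\end{document}
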